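\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\E{\mathbb{E}}\def\M{\mathbb{M}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cV{\mathcal{V}}
\def\fa{\mathfrak{a}}\def\fg{\mathfrak{g}}\def\fh{\mathfrak{h}}\def\fn{\mathfrak{n}}
\def\bb{\mathbf{b}}\def\bc{\mathbf{c}}\def\be{\mathbf{e}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}

\begin{document}
\title{Real algebraic groups and pointwise ergodic theorems}
\author{Claude}
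\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the ball averaging problem in $L^p$, $p>1$, for norm balls in an arbitrary real linear algebraic group. The averages satisfy the maximal inequality and converge almost everywhere in every probability-preserving action if and only if they converge on unitary characters. This always holds when the group has no real characters, and the conclusion passes to lattices. No radiality, semisimplicity, amenability or spectral gap is assumed. The proof rotates the averages into a maximal unipotent subgroup and then uses resolution of singularities.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Unipotent subgroups and ergodic theorems}

Let $G\subset \SL_n(\R)$ be a real algebraic group. By this we mean the identity component, in the usual topology, of the group of real points of a linear algebraic group. We assume throughout that $G$ is not compact. Fix a left Haar measure $m_G$ and any norm on the space of $n\times n$ matrices, and put
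$$B_T=\{g\in G:\ \|g\|\le T\},\qquad \beta_T=\frac{m_G|_{B_T}}{m_G(B_T)}.$$
If $G$ acts on a standard probability space $(X,\mu)$ preserving the measure, we can form the averages
$$\pi(\beta_T)f(x)=\int_G f(g^{-1}x)\,d\beta_T(g).$$
The ball averaging problem, surveyed in \cite{Ne06}, asks whether such averages converge almost everywhere. In this paper we answer the question for $f\in L^p$, $p>1$, for every $G$, every embedding and every norm.

Ergodic theorems for balls in connected Lie groups have come from two sources. For groups of polynomial growth they rest on the doubling and F\o lner properties of metric balls \cite{Wi39,Ca53,Te07,Br14}. For semisimple groups they rest mostly on spectral estimates. Radial averages were treated in \cite{Ne94,Ne97,NS97,MNS00}. Gorodnik and Nevo \cite[Ch.~1]{GN10} proved the maximal inequality for all admissible families on semisimple groups, including norm balls. They proved pointwise convergence when the action has a suitable spectral gap, and otherwise under radiality assumptions on the averages. Bowen and Nevo \cite{BN15} removed radiality for bi-sectors in simple groups of real rank one. For other groups there are theorems for specially constructed averages (see \cite{Ne06}), and for homogeneous actions with a spectral gap \cite{GN14}. A general algebraic group is neither amenable nor semisimple, and its norm balls need not be F\o lner sets even when it is abelian.

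Our starting point is the method of \cite{BN15}. There an element of a rank one group is written as $kuk'$, with $k,k'$ in a maximal compact subgroup $K$ and $u$ in a one-parameter unipotent subgroup. Ball averages thereby become rotated averages of a flow, and Birkhoff's theorem applies.

In general, a theorem of Kostant gives $G=KANK$, where $N$ is a maximal unipotent subgroup and $A$ is the split part of the center of a reductive Levi subgroup. The measures obtained on $N$ are now singular and have no usable formula. However, the decomposition can be chosen semi-algebraically. Resolution of singularities then cuts these measures into dyadic pieces, which turn out to be multi-parameter dilates of a compact family of curved measures on a free nilpotent group. We control all the pieces by one maximal function, using techniques which originate in work of Christ \cite{Ch85,Ch92} and of Ricci and Stein \cite{RS88,RS92}. The Mautner phenomenon identifies the limit. What remains is an average on the vector group $A$, and only there can convergence fail.

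\subsection{Main results}

\begin{defn}
A {\bf real character} of $G$ is a continuous homomorphism $\chi:G\to\R$ which vanishes on the unipotent radical. The balls $B_T$ {\bf drift} if there are a real character $\chi$ and a constant $C$ such that
$$\limsup_{T\to\infty}\ \beta_T\big(\{g:\ |\chi(g)-\log T|\le C\}\big)>0 .$$
They are {\bf balanced} if $\beta_T(\Omega H)\to0$ for every compact set $\Omega\subset G$ and every closed connected normal subgroup $H\ne G$.
\end{defn}

We will see that drift does not depend on the norm. Write $\E[f|H]$ for the conditional expectation of $f$ on the $H$-invariant sets.

\begin{thm}\label{thm:main}
For a real algebraic group $G\subset\SL_n(\R)$ and any norm, the following are equivalent.
\begin{enumerate}
\item The balls $B_T$ do not drift.
\item For every continuous unitary character $\chi$ of $G$, the integrals $\int\chi\,d\beta_T$ converge as $T\to\infty$.
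\item For every $1<p<\infty$, the family $\{\beta_T\}$ satisfies the strong type $(p,p)$ maximal inequality and is pointwise and mean convergent in $L^p$.
\end{enumerate}
When these conditions hold, there are finitely many closed connected non-compact normal subgroups $H_i$ and finite measures $\lambda_i$ on $G$, with $\sum_i\lambda_i(G)=1$, such that in every action and for every $f\in L^p$, $p>1$,
\begin{equation}\label{eq:limit}
\lim_{T\to\infty}\pi(\beta_T)f(x)=\sum_i\int_G\E[f|H_i](g^{-1}x)\,d\lambda_i(g)\quad\text{for a.e. }x.
\end{equation}
If the balls are also balanced, the limit is $\E[f|G]$.
\end{thm}

The terms in (3) are defined in \S\ref{sec:terms}. Without real characters there can be no drift, so we obtain:

\begin{cor}\label{cor:main}
If $G$ has no non-zero real character, then (3) and \eqref{eq:limit} hold for every embedding and every norm. This includes all perfect groups, all groups generated by unipotent elements, and all semisimple groups.
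\end{cor}

For a discrete group $\Gamma\subset \SL_n(\R)$, put $\Gamma_T=\{\gamma\in\Gamma:\|\gamma\|\le T\}$.

\begin{thm}\label{thm:lattice}
Suppose that the balls of $G$ do not drift. Let $\tilde G\subset\SL_n(\R)$ be a closed subgroup containing $G$, let $\Gamma$ be a lattice in $\tilde G$, and let $1<p<\infty$.
\begin{enumerate}
\item If $G$ has finite index in $\tilde G$, the uniform averages on $\Gamma_T$ satisfy the strong type $(p,p)$ maximal inequality and are pointwise and mean convergent in $L^p$. If $\tilde G=G$, the balls are balanced and the action of $\Gamma$ is ergodic, the limit is $\int f\,d\mu$.
\item In general, give $Y=G\backslash\tilde G$ a smooth positive measure, and let $\Gamma$ act on $(X,\mu)$ preserving $\mu$. If $\varphi\in L^p(Y\times X)$ has compact support in the first variable, then
$$\frac1{m_G(B_T)}\sum_{\gamma\in\Gamma_T}\varphi(y\gamma,\gamma^{-1}x)$$
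has a finite limit for almost every $(y,x)$. The limit is a non-zero function if $\varphi\ge0$ is non-zero.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item By \cite{BHC62}, part (1) of Theorem \ref{thm:lattice} applies to the arithmetic group $\mathbf G(\Z)$ for every $\Q$-group $\mathbf G\subset\SL_n$ such that $\mathbf G(\R)^0$ is non-compact and has no non-zero real character. For $X$ a point, part (2) was proved in \cite{GN14} when $G$ is an almost direct product of a compact group and a split torus, and for non-amenable $G$ under spectral gap hypotheses. For other stabilizers that paper assumes Sobolev regularity of $\varphi$. It also describes the limit and gives rates, which we do not.

\item For norm balls in semisimple groups, Corollary \ref{cor:main} removes the radiality, irreducibility and spectral hypotheses from the pointwise theorem of \cite{GN10}. Theorem \ref{thm:sector} below is more general: the balls may be intersected with any semi-algebraic set, for instance a bi-sector in a group of any rank.

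\item The groups $\SL_j(\R)\ltimes\R^j$, $SO^0(j,1)\ltimes\R^{j+1}$ ($j\ge2$) and $\mathrm{Sol}=SO^0(1,1)\ltimes\R^2$, in their affine representations, have balanced balls without drift. So for these groups and their lattices the limit in an ergodic action is the space average.

\item The balls of the triangular subgroup of $\SL_2(\R)$ drift. Drift depends on the embedding. For $\mathrm{GL}_2^+(\R)$ it occurs under $g\mapsto(g,\det g^{-1})$, where typically $\det g\asymp T^{-1}$. It does not occur under $g\mapsto(g,{}^tg^{-1})$, where typically $\det g\asymp1$. The latter balls are not balanced.

\item The group $\R^2$ has a unipotent representation whose balls are comparable to the sets $\{(1+x^2)(1+|y|)\le T\}$. These are not F\o lner sets, and the general form of \eqref{eq:limit} is already needed here.

\item Theorem \ref{thm:main} fails for $p=1$, by the example of Bowen and Burton \cite{BB20} for $SO^0(2,1)$. We do not treat word metrics or general left-invariant Riemannian metrics, whose balls are not given by a matrix norm.
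\end{enumerate}
\end{rem}

{\it Plan of the paper.} Section 2 fixes terminology and collects standard tools. Section 3 proves a maximal and convergence theorem for dyadic averages on nilpotent groups. In \S4.1 and \S4.2 we decompose Haar measure on $G$ into pieces to which that theorem applies, and in \S4.3 we prove Theorem \ref{thm:main}. Lattices are treated in \S5.

\section{Preliminaries}

\subsection{Averaging operators and maximal inequalities}\label{sec:terms}

An {\bf action} always means a Borel measure-preserving action on a standard probability space $(X,\mu)$. We write $\pi(g)f(x)=f(g^{-1}x)$. For a finite signed measure $\nu$ on the acting group we put $\pi(\nu)=\int\pi(g)\,d\nu(g)$, so that $\pi(\nu*\nu')=\pi(\nu)\pi(\nu')$. The total variation norm is $\|\nu\|$, and $\check\nu$ is the image of $\nu$ under inversion. Functions on a group are identified with measures through left Haar measure. Constants $C$ may change from line to line.

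A family $\{\nu_T\}_{T\ge T_0}$ satisfies the {\bf strong type $(p,p)$ maximal inequality} if
$$\Big\|\sup_{T\ge T_0}\pi(\nu_T)|f|\Big\|_p\le C_p\|f\|_p$$
in every action. It is {\bf pointwise} (respectively {\bf mean}) {\bf convergent in $L^p$} if $\pi(\nu_T)f$ converges almost everywhere (respectively in $L^p$) for every action and every $f\in L^p$. For balls, $T_0\ge2$ is any number larger than the norm of the identity matrix. By right-continuity in $T$, the suprema can be taken over countable sets.

\subsection{Standard arguments}

We use the Banach principle: in the presence of the maximal inequality, almost everywhere convergence to a bounded operator extends from a dense subspace to all of $L^p$, and implies mean convergence. We also use two classical theorems.

\begin{thm}[Wiener \cite{Wi39}]\label{thm:wiener}
Let $S\subset\R^j$ be a compact convex set with non-empty interior. In any action of $\R^j$, the supremum over $t>0$ of the uniform averages on $tS$ is bounded on $L^p$ for $p>1$. These averages converge almost everywhere to $\E[f|\R^j]$ as $t\to\infty$.
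\end{thm}

The set $S$ need not contain the origin, since the sets $tS$ are in any case F\o lner sets of fixed positive density in centered balls.

\begin{thm}[Mautner phenomenon, Moore \cite{Mo80}]\label{thm:moore}
Let $G$ be a connected Lie group with Lie algebra $\fg$, and suppose that $Y\in\fg$ and $\ad Y$ has only real eigenvalues. In any unitary representation of $G$, a vector fixed by $\exp\R Y$ is fixed by the smallest closed normal subgroup containing $\exp\R Y$.
\end{thm}

Moore proves invariance under the smallest ideal $\fh$ such that $\Ad(\exp\R Y)$ is bounded on $\fg/\fh$. When the eigenvalues are real, $\ad Y$ vanishes on $\fg/\fh$. Then $\R Y+\fh$ is an ideal, which gives the form stated.

The next lemma is a well-known bound for shifted averages; compare \cite{NaS84}.

\begin{lem}\label{lem:shift}
For any action of $\R$, any $y\in\R$, $\rho>0$ and $p>1$,
$$\Big\|\sup_{k\in\Z}\frac1{2\rho}\int_{y-\rho}^{y+\rho}\pi(2^kt)|f|\,dt\Big\|_p\le C_p\log(2+|y|/\rho)\,\|f\|_p .$$
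\end{lem}

\begin{proof}
Put $I_k=2^k[y-\rho,y+\rho]$, and restrict $k$ to one residue class modulo $\lceil\log_2(2+|y|/\rho)\rceil$. Then $I_{k'}\subset[-2^k\rho,2^k\rho]$ for $k'<k$, so $|\bigcup_{k'\le k}(I_k-I_{k'})|\le4|I_k|$. The Vitali covering argument gives the weak type $(1,1)$ inequality on $\R$ with an absolute constant. Now interpolate, transfer to the action \cite{Ca68}, and add over the residue classes.
\end{proof}

Finally we need the regularity of measures transported by analytic maps. This is a version with parameters of a lemma from \cite{Ch85,RS88,CNSW99}. Here and below, $|u|$ is the Riemannian distance from a group element $u$ to the identity.

\begin{lem}\label{lem:transport}
Let $N$ be a Lie group, $\Theta$ a compact subset of a Euclidean space, and $Q,Q'$ closed cubes, where $Q'$ may be a point. Let $\Phi_\theta(t,h)\in N$ be real-analytic in $(\theta,t,h)$ near $\Theta\times Q\times Q'$. Suppose that for each $\theta$ the differential $\partial_t\Phi_\theta$ is onto at some point of $Q\times Q'$. Let $\psi$ be smooth and supported in the interior of $Q$, and let $\rho_{\theta,h}$ be the image of $\psi(t)dt$ under $\Phi_\theta(\cdot,h)$. Then there are $C,c>0$ such that for all $\theta$ and all $0<\epsilon<1$,
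$$\int_{Q'}\sup_{|u|\le\epsilon}\|\delta_u*\rho_{\theta,h}-\rho_{\theta,h}\|\,dh\le C\epsilon^c .$$
The same holds for right translations.
\end{lem}

\begin{proof}
Write $P=\partial_t\Phi_\theta$ in an invariant frame, and put $J=\det(PP^*)$. For each $\theta$, the analytic function $J$ vanishes to finite order at every point of $Q\times Q'$. By compactness and the van der Corput sublevel estimate, $|\{J\le2a\}|\le Ca^{c}$ for $0<a<1$, uniformly in $\theta$. Put $\psi_a=\psi\cdot\chi(J/a)$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Replacing $\psi$ by $\psi_a$ changes the integral to be estimated by $O(a^c)$.

Let $W$ be a left- or right-invariant vector field of unit length at the identity. On the support of $\psi_a$ it lifts to $\tilde W=P^*(PP^*)^{-1}W(\Phi_\theta)$. For a test function $\varphi$ on $N$,
$$\Big|\int(W\varphi)(\Phi_\theta)\psi_a\,dt\Big|=\Big|\int\varphi(\Phi_\theta)\operatorname{div}(\psi_a\tilde W)\,dt\Big|\le Ca^{-2}\|\varphi\|_\infty .$$
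So translation by a small $u$ changes the image of $\psi_a\,dt$ by $O(|u|a^{-2})$ in total variation. Take $a=\epsilon^{1/3}$.
\end{proof}

\section{Ergodic theorems for nilpotent groups}

Write $\R_+=[0,\infty)$, $\Z_+=\Z\cap\R_+$, and $2^{-s}=(2^{-s_1},\dots,2^{-s_d})$ for $s\in\R^d$.

\begin{defn}\label{def:normal}
A function of $s\in[-1,\infty)^d$ is {\bf regular} if it equals $\phi(2^{-s})$ with $\phi$ real-analytic near $[0,2]^d$. A {\bf monomial} is a function $2^{\alpha\cdot s}\phi(2^{-s})$, where $\alpha\in\Z^d$ and $\phi$ is real-analytic and nowhere zero near $[0,2]^d$.

Let $N$ be a simply connected nilpotent Lie group with Lie algebra $\fn$. A map into $N$ is in {\bf normal form} if it is given by
$$u(s)=\exp\Big(\sum_{j=1}^m2^{\alpha_j\cdot s}\phi_j(2^{-s})\,Y_j\Big)u_0,\qquad Y_j\in\fn,\quad u_0\in N,$$
where the coefficients are monomials and the following hold.
\begin{itemize}
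\item No $\alpha_j$ has both a positive and a negative entry.
\item For every $\tau\in[0,1]^d$, the constant $1$ and the functions $\gamma_j^\tau(s)=2^{\alpha_j\cdot s}\phi_j(\tau2^{-s})$, $1\le j\le m$, are linearly independent on $[-1,2]^d$. The product $\tau2^{-s}$ is taken coordinatewise.
\end{itemize}
\end{defn}

This section is devoted to the following result. Its first part is close to the multi-parameter maximal theorems for polynomial maps in \cite{Ch92,RS92}, and for analytic maps at small scales in \cite{SS12}; see also \cite{GHW23}. Our maps are not polynomial and have poles, so we give a complete proof.

\begin{thm}\label{thm:nil}
Let $u$ be in normal form, and let $N$ act on $(X,\mu)$.
\begin{enumerate}
\item For $1<p<\infty$, the operator
$$\cM f=\sup_{z\in\Z_+^d}\int_{z+[0,1]^d}\pi(u(s))|f|\,ds$$
is bounded on $L^p$, with a bound independent of the action.
\item Let $J\subset\{1,\dots,m\}$ and $f\in L^\infty$. Suppose that $\pi(u_0)f$ is orthogonal to the functions fixed by all the groups $\exp\R Y_j$, $j\in J$. Then for every Borel set $E\subset[0,1]^d$,
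$$\sup\Big\{\Big|\int_{z+E}\pi(u(s))f\,ds\Big|:\ z\in\Z^d_+,\ \alpha_j\cdot z\ge\ell\text{ for all }j\in J\Big\}$$
tends to $0$ in $L^2$ as $\ell\to\infty$.
\end{enumerate}
\end{thm}

\subsection{The free nilpotent model}

Let $F$ be the simply connected group whose Lie algebra is free nilpotent of a given step on generators $W_1,\dots,W_m$. Choose a basis $Z_1,\dots,Z_q$ consisting of iterated brackets of the generators, ordered by length. The coordinates $\exp(t_1Z_1)\cdots\exp(t_qZ_q)$ identify $F$ with $\R^q$ and Haar measure with Lebesgue measure. A product measure on $\R^q$ is then a convolution of measures on the groups $\exp\R Z_i$.

For $I\subset\{1,\dots,m\}$, let $P_I$ be the endomorphism of $F$ which kills $W_i$ for $i\in I$ and fixes the other generators. It kills or fixes each basis vector, so it is a coordinate projection. Its image $F_I$ is free nilpotent on the remaining generators, and $F=N_I\rtimes F_I$ with $N_I=\ker P_I$. For $I=\{i\}$ we write $P_i,F_i,N_i$.

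For $l\in\Z^m$, the assignment $W_i\mapsto2^{l_i}W_i$ defines an automorphism of $F$ which multiplies each coordinate by a power of $2$. Let $\nu_l$ denote the image of a real measure $\nu$ under this automorphism, and define
$$\M_\nu f=\sup_{l\in\Z^m}|\pi(\nu_l)f|,\qquad [\nu]_p=\sup\|\M_\nu\|_{L^p\to L^p},\qquad\|\nu\|_*=\sup\|\pi(\nu)\|_{L^2\to L^2}.$$
The last two suprema are over all actions of $F$. Both quantities are subadditive in $\nu$. We have $\|\nu_l\|_*=\|\nu\|_*\le\|\nu\|$, and $[\nu*\nu']_p\le[\nu]_p[\nu']_p$ when $\nu\ge0$.

For the rest of this section, constants may depend on $F$, on $p\in(1,\infty)$, and on a compact set containing the supports of the undilated measures. Fix a smooth compactly supported probability density $\eta_0$ on $\R^q$, and put $\eta_j(t)=2^{qj}\eta_0(2^jt)$.

\begin{lem}\label{lem:cheap}
We have $[\kappa]_p\le C\|\kappa\|_\infty$ for a bounded function $\kappa$, and $[\nu*\eta_j]_p\le C(1+j)^q\|\nu\|$ for a measure $\nu$ and $j\ge0$.
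\end{lem}

\begin{proof}
Let $\omega$ be the uniform probability measure on a coordinate cube of side comparable to $2^{-j}$, lying in a fixed compact set. Applying Lemma \ref{lem:shift} to its $q$ factors gives $[\omega]_p\le C(1+j)^q$. The case $j=0$ proves the first claim. For the second, each $\delta_g*\eta_j$ is dominated by a constant multiple of such a measure, and we integrate against $d|\nu|(g)$.
\end{proof}

\subsection{From operator norms to maximal inequalities}

We show that for a smooth kernel the maximal function is larger than a single operator by only a logarithmic factor. The first step is an almost orthogonality estimate.

\begin{lem}\label{lem:orth}
There is $c>0$ such that, if $\kappa\in C^1_c(F)$ and $(P_i)_*\kappa=0$ for all $i$, then
$$\|\kappa_l*\check\kappa_{l'}\|_*\le C\|\kappa\|_{C^1}^2\,2^{-c|l-l'|_\infty}.$$
\end{lem}

\begin{proof}
Normalize so that $\|\kappa\|_{C^1}=1$. After taking adjoints and dilating, we may assume that $l=0$ and $l'_i=|l'|_\infty$ for some $i$. We may also assume that $a=\lfloor l'_i/2\rfloor$ is large.

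Fix a probability measure $\omega$ on $\exp\R W_i$ with a smooth, even, compactly supported density. Let $\omega^{(a)}$ be its dilate by $2^a$. Then
$$\|\omega^{(a)}*\check\kappa_{l'}-\check\kappa_{l'}\|=\|\omega^{(a-l'_i)}*\check\kappa-\check\kappa\|\le C2^{-a}.$$
So it suffices to estimate $\|\kappa*\omega^{(a)}\|_*=\|\kappa'*\omega\|_*$, where $\kappa'$ is the image of $\kappa$ under the dilation which multiplies $W_i$ by $2^{-a}$ and fixes the other generators.

Write elements of $F$ as $hu$ with $h\in F_i$ and $u\in N_i$. Haar measure is $dh\,du$, and the last dilation fixes $h$ and contracts $u$. Put $\kappa''=\check\kappa'*\kappa'$, which is the dilate of the bounded function $\check\kappa*\kappa$. Then both $|\kappa'|$ and $|\kappa''|$ are dominated by $C\,dh\otimes d\upsilon(u)$, where $h$ ranges over a fixed cube and $\upsilon$ is a probability measure on $\{|u|\le C2^{-a}\}$.

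Let $S=\pi(\kappa'*\omega)$ and $\omega_2=\omega*\omega$. For every $r\ge1$,
$$(SS^*)^r=\pi\big(\kappa'*\omega_2*(\kappa''*\omega_2)^{*(r-1)}*\check\kappa'\big).$$
Expanding each factor $\kappa''$ as an integral of point masses gives
\begin{equation}\label{eq:power}
\|S\|^{2r}\le C\int\|\kappa'*\rho_g\|\,d|\kappa''|(g_1)\cdots d|\kappa''|(g_{r-1}),
\end{equation}
where $\rho_g$ is the image of $\omega_2^{\otimes r}$ under the polynomial map
$$\Phi(t;g)=\prod_{j=0}^{r-1}\exp\big(t_j\Ad(g_1\cdots g_j)W_i\big)\in N_i .$$
Since $(P_i)_*\kappa'=0$, we have $\kappa'*\rho_g=\int\delta_h*(\delta_u*\rho_g-\rho_g)\,d\kappa'(hu)$. Hence
\begin{equation}\label{eq:cancel}
\|\kappa'*\rho_g\|\le C\sup\{\|\delta_u*\rho_g-\rho_g\|:\ u\in N_i,\ |u|\le C2^{-a}\}.
\end{equation}

The groups $\exp(\R\Ad(h)W_i)$, $h\in F_i$, generate a normal subgroup of $F$, which must be $N_i$. Finitely many of them generate the abelianization of $N_i$, and hence $N_i$ itself, by nilpotence. So $N_i$ is a countable union of images of product maps, and by Sard's theorem one of these maps has a regular point. Thus we can fix $r$, depending only on $F$, such that $\partial_t\Phi(t;h)$ is onto for some $t$ and some $h\in F_i^{r-1}$. As $\Phi$ is polynomial, such points exist in any product of cubes.

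Now write $g_j=h_ju_j$ and regard $\theta=(u_1,\dots,u_{r-1})$ as a parameter. The hypothesis of Lemma \ref{lem:transport} holds for $\theta$ in a compact neighborhood of the identity. That lemma, \eqref{eq:power} and \eqref{eq:cancel} give $\|S\|^{2r}\le C2^{-ca}$.
\end{proof}

\begin{prop}\label{prop:log}
Let $\kappa\in C_c^1(F)$, $\epsilon>0$ and $R\ge2$. If $\|\kappa\|_*\le\epsilon$ and $\|\kappa\|_{C^1}\le R\epsilon$, then $[\kappa]_2\le C\epsilon(\log R)^m$.
\end{prop}

\begin{proof}
We may take $\epsilon=1$. Suppose first that $(P_i)_*\kappa=0$ for all $i$. Schur's test for the operator matrix $(\pi(\kappa_l)\pi(\kappa_{l'})^*)_{l,l'}$ and Lemma \ref{lem:orth} give
$$\|\M_\kappa f\|_2^2\le\sum_l\|\pi(\kappa_l)f\|_2^2\le\sum_{l}\min\big(1,CR^22^{-c|l|_\infty}\big)\|f\|_2^2\le C(\log R)^m\|f\|_2^2 .$$

For the general case we use induction on $m$, the case $m=0$ being trivial. Fix a smooth compactly supported probability density on $\R$, and let $\theta_I$ be its product over the coordinates of $N_I$. Then $[\theta_I]_2\le C$, by the maximal inequality for flows. Put
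$$\kappa^\sharp=\sum_{I\subset\{1,\dots,m\}}(-1)^{|I|}\,\theta_I*(P_I)_*\kappa .$$
For $i\notin I$, the terms indexed by $I$ and $I\cup\{i\}$ cancel under $(P_i)_*$. So $(P_i)_*\kappa^\sharp=0$ for all $i$. Since $F=N_I\rtimes F_I$, each term is a function on $F$ of $C^1$ norm at most $CR$. Actions of $F_I$ pull back to actions of $F$, so $\|(P_I)_*\kappa\|_*\le1$, whether this is computed on $F_I$ or on $F$. The first case therefore bounds $[\kappa^\sharp]_2$.

The term with $I=\emptyset$ is $\kappa$. For $I\neq\emptyset$ we have $[\theta_I*(P_I)_*\kappa]_2\le C[(P_I)_*\kappa]_2$, and the induction hypothesis applies on $F_I$.
\end{proof}

\subsection{Proof of the theorem for nilpotent groups}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
Take $F$ of the same step as $N$, acting on $X$ through the homomorphism $W_j\mapsto Y_j$. Let $\psi$ be a smooth real function supported in the interior of $Q=[-1,2]^d$. For $\tau\in[0,1]^d$, let $\nu^\tau$ be the image of $\psi(s)ds$ under
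$$\gamma^\tau(s)=\exp\Big(\sum_j\gamma^\tau_j(s)W_j\Big).$$
Then
\begin{equation}\label{eq:lift}
\int\psi(s)\,\pi(u(z+s))f\,ds=\pi(\nu^\tau_l)\pi(u_0)f,\qquad\text{where }\tau=2^{-z},\ \ l_j=\alpha_j\cdot z .
\end{equation}

{\it Smoothing.} We claim that, uniformly in $\tau$,
\begin{equation}\label{eq:smooth}
\|\nu^\tau*\delta_g-\nu^\tau\|_*\le C|g|^c .
\end{equation}
Consider the maps $\Phi_r^\tau=\prod_{i=1}^r\gamma^\tau(s_{2i-1})^{-1}\gamma^\tau(s_{2i})$ on $Q^{2r}$. For fixed $\tau$, the union of their images is a subgroup of $F$. By the linear independence in Definition \ref{def:normal}, the derivatives of $(\gamma_1^\tau,\dots,\gamma_m^\tau)$ span $\R^m$. So the image of this subgroup in the abelianization $\R^m$ contains an open set, and the subgroup is all of $F$. By Sard's theorem some $\Phi^\tau_r$ has a regular point. This property persists when $r$ is increased or $\tau$ is perturbed. By compactness a single $r$, which we take to be a power of $2$, works for all $\tau$.

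Put $S=\pi(\nu^\tau)$ and $U=\pi(g)-1$. Lemma \ref{lem:transport}, applied to $(\check\nu^\tau*\nu^\tau)^{*r}$, gives $\|(S^*S)^rU\|\le C|g|^c$. Iterating the inequality $\|SU\|^2\le2\|S^*SU\|$ gives $\|SU\|^{2r}\le C\|(S^*S)^rU\|$. This proves \eqref{eq:smooth}, with a smaller $c$.

{\it The maximal inequality.} For $j\ge1$ put $\kappa^{\tau,j}=\nu^\tau*(\eta_j-\eta_{j-1})$. By \eqref{eq:smooth} we have $\|\kappa^{\tau,j}\|_*\le C2^{-cj}$, and clearly $\|\kappa^{\tau,j}\|_{C^1}\le C2^{(q+1)j}$. Proposition \ref{prop:log} gives $[\kappa^{\tau,j}]_2\le Cj^m2^{-cj}$. Lemma \ref{lem:cheap} gives $[\kappa^{\tau,j}]_p\le C_pj^q$ for every $p>1$. By interpolation,
$$[\kappa^{\tau,j}]_p\le C_p2^{-c_pj}\quad\text{with }c_p>0,\qquad 1<p<\infty.$$

We must also take a supremum over $\tau\in\mathcal T=\{2^{-z}:z\in\Z_+^d\}$. The set $\mathcal T$ has a $2^{-(q+2)j}$-net with $O(j^d)$ points. If $\tau'$ is the point of the net nearest to $\tau$, then
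$$\|\kappa^{\tau,j}-\kappa^{\tau',j}\|_\infty\le C2^{(q+1)j}|\tau-\tau'|\le C2^{-j}.$$
So all these differences are dominated by $C2^{-j}$ times the indicator function of one compact set. Hence the operator $\sup_{\tau\in\mathcal T}\M_{\kappa^{\tau,j}}$ has norm $O(j^d2^{-c_pj}+2^{-j})$ on $L^p$. Summing the tail of this series, and decreasing $c_p$, we get
\begin{equation}\label{eq:tail}
\Big\|\sup_{\tau\in\mathcal T}\M_{\nu^\tau-\nu^\tau*\eta_j}f\Big\|_p\le C_p2^{-c_pj}\|f\|_p\qquad(j\ge0).
\end{equation}
The functions $\nu^\tau*\eta_0$ are uniformly bounded, so Lemma \ref{lem:cheap} and \eqref{eq:tail} show that $\sup_{\tau\in\mathcal T}\M_{\nu^\tau}$ is bounded on $L^p$. Taking $\psi\ge1_{[0,1]^d}$ in \eqref{eq:lift} proves (1).

{\it Convergence.} Since $f$ is bounded, we may approximate $1_E$ in $L^1(Q)$ by a smooth $\psi$. Consider the functions $f'\in L^2$ for which
$$\sup\{|\pi(\nu_l^\tau)f'|:\ \tau\in\mathcal T,\ l_i\ge\ell\text{ for all }i\in J\}\longrightarrow0\quad\text{in }L^2\text{ as }\ell\to\infty.$$
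By the maximal inequality they form a closed subspace. Let $f'=\pi(\exp tW_i)f''-f''$, with $i\in J$ and $f''$ bounded. For fixed $j$, the kernels $\nu^\tau*\eta_j$ are bounded in $C^1$, so $\|\pi((\nu^\tau*\eta_j)_l)f'\|_\infty=O(2^{-l_i})$ uniformly in $\tau$ and in the other entries of $l$. Together with \eqref{eq:tail}, this shows that $f'$ lies in the subspace. Such coboundaries span a dense subspace of the orthogonal complement of the functions fixed by all $\exp\R Y_i$, $i\in J$. By \eqref{eq:lift}, this proves (2).
\end{proof}

\section{Ergodic theorems for general real algebraic groups}

\subsection{Structure theory for real algebraic groups}

Let $d=\dim G$. Write $G=R\ltimes U$, with $U$ the unipotent radical and $R$ connected reductive. Then $R=A\times(Z_cS)$, where $A\cong\R_{>0}^{\dim A}$ is the split part of the connected center of $R$, $Z_c$ is its compact part, and $S$ is semisimple with finite center. Take an Iwasawa decomposition $S=K_SA_SN_S$, and put
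$$K=Z_cK_S,\qquad N=N_SU .$$
The group $K$ is compact and commutes with $A$, and $N$ is unipotent. Let $\fa$ be the Lie algebra of $A$. The projection $G\to A$ kills $K$ and $N$, and through it every linear form on $\fa$ defines a real character.

\begin{lem}[$KANK$ decomposition]\label{lem:KANK}
Every $g\in G$ can be written as $g=kauk'$, where $k,k'\in K$, $a\in A$ and $u\in N$ are semi-algebraic functions of $g$.
\end{lem}

\begin{proof}
By Kostant's convexity theorem \cite{Ko73}, the Iwasawa projection of $\exp(Y)K_S$, for $\exp Y\in A_S$, is the convex hull of the Weyl orbit of $Y$. This hull contains $0$, so $S=K_SN_SK_S$. Since $U$ is normal, $G=KANK$. The groups $K$, $A$ and $N$ are semi-algebraic, so the product map has a semi-algebraic section by definable choice \cite[Ch.~6]{vdD98}.
\end{proof}

\begin{defn}
A {\bf chart} is a map $g:\R_+^d\to G$, together with vectors $\bb,\bc\in\Z^d$, with the following properties.
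\begin{itemize}
\item[(C1)] $g_*(2^{\bb\cdot s}ds)\le Cm_G$.
\item[(C2)] The matrix function $2^{-\bc\cdot s}g(s)$ is regular, and its norm is bounded away from zero.
\item[(C3)] $g(s)=k(s)\exp(\Lambda s+w(s))\,u(s)\,k'(s)$, where $k,k'$ are regular with values in $K$, $w$ is regular with values in $\fa$, $\Lambda:\R^d\to\fa$ is linear, and $u$ is a map into $N$ in normal form.
\end{itemize}
A {\bf chart measure} is a measure $g_*(\psi(s)2^{\bb\cdot s}ds)$, where $\psi\ge0$ is a continuous function of $2^{-s}\in[0,1]^d$.
\end{defn}

\begin{prop}\label{prop:charts}
For every semi-algebraic set $D\subset G$, the measure $m_G|_D$ is a finite sum of chart measures.
\end{prop}

\begin{proof}
Embed $D$ in a Euclidean space by the semi-algebraic map $g\mapsto(g,\max|g_{ij}|,k,a,u,k')$, using the coordinates of $\R_{>0}^{\dim A}$ for $a$. After discarding a null set and cutting $D$ into finitely many parts, we may assume that the image is Zariski dense in an irreducible variety of dimension $d$.

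By a {\it model} we mean a non-singular projective real variety birational to this one. Its real points form a compact analytic manifold. Up to null sets, $D$ is identified with a subset of each model, described by the signs of finitely many non-zero rational functions. The coordinates of the embedding are rational functions on the model. Haar measure is $|\varpi|$, where the rational $d$-form $\varpi$ is the pull-back of a left-invariant algebraic volume form.

We use Hironaka's theorem \cite{Hi64} in the following form. Models exist. Given a model $M$ and finitely many non-zero rational functions and $d$-forms, there is a birational morphism of models $M'\to M$ such that, in suitable analytic coordinates centered at any real point of $M'$, each of them is a Laurent monomial times a non-vanishing analytic function or form. We say that they have been {\it monomialized}. If $v$, $v'$ and $v-v'$ are monomialized, then at each point one of $v/v'$ and $v'/v$ is analytic \cite[Lemma 4.7]{BM88}.

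Call a real point $\xi$ of a model {\it covered} if it has a neighborhood such that, for each continuous $\psi\ge0$ supported in that neighborhood, $\psi\, m_G|_D$ is a finite sum of chart measures. If all real points above $\xi$ in some $M'\to M$ are covered, then so is $\xi$, by compactness and a partition of unity. For the same reason, it suffices to show that every point is covered.

Let $\cV$ be the space of rational functions spanned by $1$ and the coordinates of $\log(uu_0^{-1})$, for all $u_0\in N$. It is finite-dimensional, because these coordinates are polynomials of bounded degree in $u$. Write $v\succ v'$ at $\xi$ if $v'/v$ is analytic near $\xi$ and vanishes at $\xi$. This relation persists at points above $\xi$. A {\it flag of length $j$} at $\xi$ is a decomposition
$$\cV=\R v_1\oplus\dots\oplus\R v_j\oplus\cV_j\quad\text{with}\quad v_1\succ\dots\succ v_j\succ v\ \text{ for all }v\in\cV_j .$$
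Every point has a flag of length $0$. We prove by downward induction on $j$ that a point with a flag of length $j$ is covered.

Suppose that $\cV_j\ne0$. Monomialize a basis of $\cV_j$ and the differences of its elements. At each real point $\xi'$ above $\xi$, some basis element $v_{j+1}$ divides all the others. Setting $\cV_{j+1}=\{v\in\cV_j:(v/v_{j+1})(\xi')=0\}$ gives a flag of length $j+1$ at $\xi'$. So all such points are covered, and hence so is $\xi$.

It remains to treat the case $\cV_j=0$. Monomialize the $v_i$, the form $\varpi$, the non-zero coordinates of the embedding, and the functions describing $D$. Let $y_1,\dots,y_d$ be the resulting coordinates at a point above $\xi$. The exponents of the $v_i$ are distinct and totally ordered coordinatewise. Let $v_{i_0}$ be the first basis element which occurs in the expansion of $1$. Then $1/v_{i_0}$ is analytic and non-vanishing, so $v_{i_0}$ has exponent $0$. Replace it by $1$ and renumber. We obtain a basis $1,v_1,\dots,v_m$ of $\cV$ in which the $v_i$ have distinct non-zero exponents, none with entries of both signs.

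Let $\ell$ be the linear form on $\cV$ with $\ell(1)=1$ and $\ell(v_i)=0$, and apply it coordinatewise to $\fn$-valued functions. We claim that $\ell(\log(uu_0^{-1}))=0$ for some $u_0\in N$. Indeed, suppose that $Z=\ell(\log(uu_0^{-1}))$ lies in a given term of the lower central series. Modulo the next term, $\log(uu_0^{-1}\exp(-Z))\equiv\log(uu_0^{-1})-Z$. So replacing $u_0$ by $\exp(Z)u_0$ moves $Z$ into the next term, and the claim follows after finitely many steps. Thus
$$u=\exp\Big(\sum_{i=1}^mv_iY_i\Big)u_0\qquad\text{for some }Y_i\in\fn .$$

Near the origin, each orthant is either contained in $D$ or disjoint from it, up to a null set. On an orthant of the first kind substitute $y_i=\pm\epsilon2^{-s_i}$, with $\epsilon$ small. The monomialized functions become monomials in the sense of Definition \ref{def:normal}, and a bounded monomial is regular. The density $|\varpi|$ gives $\bb$ and (C1). The function $\max|g_{ij}|$ gives $\bc$ and (C2). The entries of $k$ and $k'$ are bounded, hence regular. The coordinates of $a$ are positive monomials, so $\log a=\Lambda s+w(s)$. The relations among all these functions hold almost everywhere, and so everywhere by continuity.

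Finally, as $\epsilon\to0$ the functions $\gamma_i^\tau$, after multiplication by constants, converge uniformly in $\tau$ and $s\in[-1,2]^d$ to the exponentials $2^{\alpha_i\cdot s}$. These exponentials and $1$ are linearly independent. So $u$ is in normal form when $\epsilon$ is small. Each orthant of the first kind is therefore a chart, and the neighborhood $\{\max|y_i|<\epsilon\}$ shows that the point is covered.
\end{proof}

\subsection{The volume of balls and the split torus}

Fix a semi-algebraic set $D\subset G$. Apply Proposition \ref{prop:charts} to $D$ and to its complement. This writes $m_G$ as a finite sum of chart measures, and from now on we consider only these charts. Put $T=2^t$.

In each chart, (C2) gives $\log_2\|g(s)\|=\bc\cdot s+v(s)$, where $v$ is a continuous function of $2^{-s}\in[0,1]^d$. The norm is bounded below on $\SL_n(\R)$, so all $c_i\ge0$. Balls have finite measure, so (C1) shows that $b_i<0$ whenever $c_i=0$. Since $m_G$ is infinite, some chart has some $b_i\ge0$. Let $\sigma\ge0$ be the maximum of $b_i/c_i$ over all charts and all $i$ with $c_i>0$.

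For a given chart put
$$\be=\sigma\bc-\bb,\qquad I=\{i:\ b_i=\sigma c_i\}.$$
Thus $c_i>0$ for $i\in I$, and the entries of $\be$ outside $I$ are positive. Write $s=s'+s''$, with $s'\in\R_+^I$ and $s''$ supported outside $I$. The notation $s'\to\infty$ means that $\min_{i\in I}s_i\to\infty$. Call the chart {\bf principal} if $|I|$ takes its maximal value $r_0\ge1$ among the charts. Define
$$r=\begin{cases}r_0-1&\text{if }\sigma>0,\\ r_0&\text{if }\sigma=0,\end{cases}\qquad V(T)=T^\sigma t^r .$$

We attach three measures to the chart:
\begin{align*}
d\zeta_t(s)&=V(T)^{-1}\,1_{\{\|g(s)\|\le T\}}\,\psi(s)2^{\bb\cdot s}\,ds,\\
d\bar\zeta_t(s)&=V(T)^{-1}\,1_{\{\bc\cdot s\le t+C_0\}}\,2^{\bb\cdot s}\,ds,\\
d\omega_t(s')&=1_{\{\bc\cdot s'\le t\}}\,2^{\sigma(\bc\cdot s'-t)}\,ds' .
\end{align*}
The sum of the measures $g_*\zeta_t$ over all charts is $V(T)^{-1}m_G|_{B_T}$. We choose $C_0$ so large that $\{\bc\cdot s\le t+C_0\}$ contains every unit cube meeting the support of $\zeta_t$. Then $\zeta_t\le C\bar\zeta_t$, and
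\begin{equation}\label{eq:bar}
d\bar\zeta_t=2^{\sigma C_0}\,t^{-r}\,d\omega_{t+C_0-\bc\cdot s''}(s')\ 2^{-\be\cdot s''}ds'' .
\end{equation}

If $I=\emptyset$, the mass of $\omega_t$ is $2^{-\sigma t}$ for $t\ge0$. Otherwise it is asymptotic to a positive multiple of $t^{|I|-1}$ when $\sigma>0$, and of $t^{|I|}$ when $\sigma=0$. So the masses $\|\bar\zeta_t\|$, $t\ge1$, are bounded, and they tend to $0$ unless the chart is principal.

For a principal chart we have $\|\omega_t\|\sim C_It^r$ with $C_I>0$. For each fixed $\ell$, the set $\{\min_{i\in I}s_i\le\ell\}$ has $\omega_t$-measure $o(t^r)$, and hence
\begin{equation}\label{eq:escape}
\bar\zeta_t\big(\{\min_{i\in I}s_i\le\ell\}\big)\longrightarrow0 .
\end{equation}
Let $v_\infty(s'')$ and $\psi_\infty(s'')$ be the limits of $v$ and $\psi$ as $s'\to\infty$. For fixed $s''$, replacing $v$ and $\psi$ by these limits changes the corresponding slice of $\zeta_t$ by $o(1)$ in total variation. Indeed, we may restrict to large $s'$, and changing $t$ by $\epsilon$ changes $\omega_t$ by $O(\epsilon t^r)$. By dominated convergence in $s''$,
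\begin{equation}\label{eq:model}
\big\|\,d\zeta_t-t^{-r}\,d\omega_{t-t_0(s'')}(s')\,d\lambda_0(s'')\big\|\longrightarrow0,
\end{equation}
where $t_0(s'')=\bc\cdot s''+v_\infty(s'')$, and $d\lambda_0=\psi_\infty2^{-\sigma v_\infty-\be\cdot s''}ds''$ is a finite measure.

The first part of the next lemma is of a well-known type; see \cite{GW07,Ma07,BO12}. Let $\beta_T^D$ be the restriction of $\beta_T$ to $D$.

\begin{lem}\label{lem:volume}
\begin{enumerate}
\item The ratio $m_G(B_T)/V(T)$ has a finite positive limit. Neither $V$ nor the presence of drift depends on the norm.
\item $\lim_{h\to e}\limsup_{T\to\infty}\|\delta_h*\beta_T^D-\beta_T^D\|=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The limit in (1) exists by \eqref{eq:model}. It is positive by (C1), applied to a principal chart. The remaining claims in (1) follow because any two norms are equivalent.

Part (1) implies that for each compactly supported probability measure $\eta$ on $G$,
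\begin{equation}\label{eq:dom}
\beta_T\le C\,\eta*\beta_{CT},
\end{equation}
since $B_T\subset hB_{CT}$ for $h$ in the support of $\eta$.

For $h$ near $e$, the set $hB_T\triangle B_T$ lies in a shell $B_{(1+C|h|)T}\setminus B_{(1-C|h|)T}$, whose measure is controlled by (1). So for (2) it remains to bound $\beta_T(hD\triangle D)$. Let $\Omega$ be a compact neighborhood of $e$. By \eqref{eq:dom},
$$\beta_T(hD\triangle D)\le C\sup_{g\in G}m_G\big(\Omega\cap(hDg^{-1}\triangle Dg^{-1})\big).$$
The set on the right lies within distance $O(|h|)$ of the boundary of $Dg^{-1}$ in $G$. These boundaries form a semi-algebraic family of sets of dimension less than $d$. So their intersections with a fixed bounded set can be covered by $O(\epsilon^{1-d})$ balls of radius $\epsilon$, uniformly in $g$ \cite[Ch.~5]{YC04}. Hence the supremum is $O(|h|)$.
\end{proof}

The absence of drift is used only through the following lemma. Put $A_I=\exp\Lambda(\R^I)$.

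\begin{lem}\label{lem:torus}
Suppose that the balls do not drift, and let $G$ act on $(X,\mu)$.
\begin{enumerate}
\item For every chart and every $p>1$, the operator $\cB f=\sup_{t\ge1}\int\pi(\exp\Lambda s)|f|\,d\bar\zeta_t(s)$ is bounded on $L^p$, with a bound independent of the action.
\item For a principal chart and bounded $f$,
$$t^{-r}\int\pi(\exp\Lambda s')f\,d\omega_t(s')\longrightarrow C_I\,\E[f|A_I]\quad\text{almost everywhere.}$$
\end{enumerate}
\end{lem}

\begin{proof}
Put $\cA f=\sup_{t\ge0}(1+t)^{-r}\int\pi(\exp\Lambda s')|f|\,d\omega_t(s')$. By \eqref{eq:bar},
$$\cB f\le C\int\pi(\exp\Lambda s'')\cA f\ 2^{-\be\cdot s''}ds'' .$$
So for (1) it suffices to bound $\cA$.

Suppose that $|I|\le r$. The measure $\omega_t$ is dominated by Lebesgue measure on the simplex $\{\bc\cdot s'\le t\}$, so Theorem \ref{thm:wiener} bounds $\cA$. If such a chart is principal, then $\sigma=0$, the two measures are equal, and (2) also follows.

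In the remaining case $\sigma>0$, the chart is principal, and $|I|=r+1$. We claim that there is $z\in\R^I$ with $\Lambda z=0$ and $\bc\cdot z=1$. If not, there is a linear form $\chi$ on $\fa$ such that $\bc\cdot s'=\chi(\Lambda s')$ on $\R^I$. Consider the region
$$|s''|\le1,\qquad t-C_1-1\le\bc\cdot s'\le t-C_1,$$
where $C_1$ is a large constant. Its image lies in $B_T$, and by (C1) has Haar measure at least $V(T)/C$. On this image the real character defined by $(\log2)\chi$ equals $\log T+O(1)$. So the balls drift, a contradiction.

Let $\Sigma=\{s'\in\R_+^I:\bc\cdot s'=1\}$, and let $\upsilon_y$ be the uniform probability measure on $y\Sigma$. Up to a constant factor,
$$\omega_t=\int_0^t2^{\sigma(y-t)}y^r\,\upsilon_y\,dy .$$
Since $\Lambda z=0$, the measure $\upsilon_y$ acts on $X$ in the same way as the uniform measure on $y(\Sigma-z)$. Now $\Sigma-z$ is a simplex with non-empty interior in the vector space $\{s'\in\R^I:\bc\cdot s'=0\}$, and $\Lambda$ maps this space onto $\Lambda(\R^I)$. Theorem \ref{thm:wiener} therefore gives the maximal inequality for the $\upsilon_y$, and their convergence to $\E[f|A_I]$. Integrating in $y$ proves both claims.
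\end{proof}

\subsection{Proof of the ergodic theorems for algebraic groups}

\begin{thm}\label{thm:sector}
Suppose that the balls do not drift, and let $1<p<\infty$. Then $\{\beta_T\}$ satisfies the strong type $(p,p)$ maximal inequality. For every semi-algebraic $D\subset G$, there are finitely many closed connected normal subgroups $H_i$ and finite measures $\lambda_i$ on $G$ such that, in every action and for every $f\in L^p$,
$$\pi(\beta_T^D)f\longrightarrow\cL f:=\sum_i\pi(\lambda_i)\E[f|H_i]$$
almost everywhere and in $L^p$. Moreover, $\liminf_T\beta_T(\Omega H_i)>0$ for some compact $\Omega$ and all $i$.
\end{thm}

\begin{proof}
{\it Step 1: the maximal inequality.} Let $m_K$ be the Haar probability measure on $K$, and let $\eta$ be the uniform probability measure on a ball in the vector group $A$. We have $B_T\subset KB_TK\subset B_{CT}$, and $m_G$ is bi-$K$-invariant. Together with \eqref{eq:dom}, this gives
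$$\beta_T\le C\,\eta*m_K*\beta_{CT}*m_K .$$
It therefore suffices to treat the measures $\eta*m_K*g_*\zeta_t*m_K$ for one chart. By (C3), and since $A$ commutes with $K$,
$$\eta*m_K*\delta_{g(s)}*m_K=m_K*\eta*\delta_{\exp(\Lambda s+w(s))}*\delta_{u(s)}*m_K .$$
There is a finite measure $\eta'$ on $A$ such that $\eta*\delta_{\exp(\Lambda s+w(s))}\le\eta'*\delta_{\exp\Lambda\tilde s}$ whenever $s$ and $\tilde s$ lie in the same unit cube. On each cube $z+[0,1]^d$ which meets the support of $\zeta_t$, integrate first in $s$ and then in $\tilde s$. Adding over the cubes gives
$$\pi(\eta*m_K*g_*\zeta_t*m_K)|f|\le C\,\pi(m_K*\eta')\,\cB\cM\,\pi(m_K)|f| .$$
The right side does not depend on $t$. It is bounded on $L^p$ by Theorem \ref{thm:nil}(1) and Lemma \ref{lem:torus}(1).

{\it Step 2: reduction to one chart.} By the Banach principle we may assume that $f=\pi(\eta_0)f_0$, with $\eta_0\in C_c(G)$ and $f_0$ a bounded Borel function. For such $f$, the map $g\mapsto\pi(g)f$ is continuous in the supremum norm. Charts which are not principal contribute $o(1)$ uniformly.

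Fix a principal chart. In the normal form of $u$, let $J$ be the set of $j$ such that $\alpha_j$ has a positive entry in a position belonging to $I$. Let $L$ be the smallest closed normal subgroup of $G$ containing $\exp\R Y_j$ for all $j\in J$. Let $H$ be the smallest one containing $L$ and $A_I$. Both are connected. Each $\ad Y_j$ is nilpotent, and $\ad\fa$ is diagonalizable over $\R$. So by Theorem \ref{thm:moore}, a function fixed by all $\exp\R Y_j$, $j\in J$, is fixed by $L$, and a function fixed by $L$ and $A_I$ is fixed by $H$.

We will find a finite measure $\lambda$, independent of the action, such that for every probability density $\eta\in C_c(G)$,
\begin{equation}\label{eq:goal}
\pi(\eta*g_*\zeta_t)f\longrightarrow\pi(\eta)\pi(\lambda)\E[f|H]\quad\text{almost everywhere.}
\end{equation}
This suffices. Adding over the principal charts of $D$ and using Lemma \ref{lem:volume}(1), we get $\pi(\eta*\beta^D_T)f\to\pi(\eta)\cL f$, with $\cL$ of the stated form. Therefore
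$$\limsup_T|\pi(\beta_T^D)f-\cL f|\le\|f\|_\infty\limsup_T\|\eta*\beta_T^D-\beta_T^D\|+|\pi(\eta)\cL f-\cL f| .$$
By Lemma \ref{lem:volume}(2), the right side tends to $0$ in $L^2$ as the support of $\eta$ shrinks to $e$.

Since $L$ is normal, $\E[\,\cdot\,|L]$ commutes with $G$. So $f_2=\E[f|L]$ and $f_1=f-f_2$ have the same form as $f$. We prove \eqref{eq:goal} for each of them.

{\it Step 3: the function $f_1$.} Here the limit should be $0$. Fix $\epsilon>0$. Subdivide all the unit cubes, in the same way, into congruent small cubes $Q$, and let $s_Q$ be the lowest corner of $Q$. Put $h(s)=k(s)\exp(\Lambda s+w(s))$. If the subdivision is fine enough, the following hold.
\begin{itemize}
\item $\|\eta*\delta_{h(s)}-\eta*\delta_{h(s_Q)}\|\le\epsilon$ for $s\in Q$, because $h(s)h(s_Q)^{-1}$ is uniformly close to $e$.
\item There are elements $k_Q$, taken from a finite subset of $K$, with $\sup_X|\pi(k'(s))f_1-\pi(k_Q)f_1|\le\epsilon$ for $s\in Q$.
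\item For large $t$, the measure $\zeta_t$ is within $\epsilon$ of the measure which spreads the mass $\zeta_t(Q)$ uniformly over each $Q$.
\end{itemize}
For the last point, note that $\psi$ and $v$ are uniformly continuous. The cubes meeting $\{\|g(s)\|=T\}$ are thus mapped into a thin shell, and have small total mass by (C1) and Lemma \ref{lem:volume}(1).

It follows that for large $t$,
$$|\pi(\eta*g_*\zeta_t)f_1|\le C\epsilon+\sum_Q\zeta_t(Q)\,\pi(\eta*\delta_{h(s_Q)})|f_Q|,\qquad f_Q=\frac1{|Q|}\int_Q\pi(u(s))\pi(k_Q)f_1\,ds .$$
For an integer $\ell\ge1$, let $\Psi_\ell$ be the supremum of $|f_Q|$ over the cubes $Q$ contained in $\{\min_{i\in I}s_i\ge\ell\}$. If such a cube lies in $z+[0,1]^d$, then $\alpha_j\cdot z\ge\ell$ for all $j\in J$, because these $\alpha_j$ have no negative entry. There are finitely many positions of $Q$ inside a unit cube, and finitely many elements $k_Q$. Each function $\pi(u_0k_Q)f_1$ is orthogonal to the $L$-invariant functions. So Theorem \ref{thm:nil}(2) gives $\|\Psi_\ell\|_2\to0$.

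By \eqref{eq:escape}, the remaining cubes have total mass $o(1)$ as $t\to\infty$. There is a non-negative $\eta'\in C_c(G)$ with $\eta*\delta_{h(s_Q)}\le\eta'*\delta_{\exp\Lambda s}$ for all $Q$ and all $s\in Q$. Hence
$$\limsup_{t\to\infty}|\pi(\eta*g_*\zeta_t)f_1|\le C\epsilon+C\,\pi(\eta')\cB\Psi_\ell .$$
Let $\ell\to\infty$, using Lemma \ref{lem:torus}(1), and then let $\epsilon\to0$.

{\it Step 4: the function $f_2$.} Let $u^\flat(s)$ be obtained from the normal form of $u(s)$ by omitting the terms with $j\in J$. The two maps agree modulo $L$, so they act in the same way on $L$-invariant functions. The exponents occurring in $u^\flat$ have no positive entry in $I$. So the limits
$$g_1(s'')=\lim_{s'\to\infty}k(s)\exp(\Lambda s''+w(s)),\qquad g_2(s'')=\lim_{s'\to\infty}u^\flat(s)k'(s)$$
exist, locally uniformly in $s''$. The map $g\mapsto\eta*\delta_g$ is continuous in total variation, and $g\mapsto\pi(g)f_2$ is continuous in the supremum norm. By \eqref{eq:bar}, \eqref{eq:escape} and \eqref{eq:model}, almost everywhere
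$$\pi(\eta*g_*\zeta_t)f_2=\int\pi(\eta*\delta_{g_1(s'')})\Big(t^{-r}\!\int\pi(\exp\Lambda s')\,\pi(g_2(s''))f_2\,d\omega_{t-t_0(s'')}(s')\Big)d\lambda_0(s'')+o(1).$$
The expression in parentheses is uniformly bounded. By Lemma \ref{lem:torus}(2), for each $s''$ it converges almost everywhere to
$$C_I\,\E[\pi(g_2(s''))f_2\,|A_I]=C_I\,\pi(g_2(s''))\E[f|H].$$
The equality holds because the projections $\E[\,\cdot\,|A_I]$ and $\E[\,\cdot\,|L]$ commute and have product $\E[\,\cdot\,|H]$, which commutes with $G$. Fubini's theorem and dominated convergence now give \eqref{eq:goal}, where $\lambda$ is the image of $C_I\lambda_0$ under $s''\mapsto g_1(s'')g_2(s'')$.

Finally, $u^\flat$ is bounded on $\{|s''|\le1\}$, so $g$ maps this region into $\Omega H$ for some compact $\Omega$. By (C1), we get $m_G(B_T\cap\Omega H)\ge V(T)/C$ for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
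Theorem \ref{thm:sector} with $D=G$ shows that (1) implies (3) and \eqref{eq:limit}. Taking $f=1$ gives $\sum_i\lambda_i(G)=1$. The last assertion of that theorem shows that each $H_i$ is non-compact, and that $H_i=G$ when the balls are balanced.

To see that (3) implies (2), let $G$ act on the unit circle through $\chi^{-1}$ and take $f(x)=x$.

Now assume (2), and let $\chi$ be a real character. Write $e^{-y^2}=\int_\R\phi(\theta)e^{i\theta y}d\theta$, where $\phi$ is a Gaussian. Then
$$\int_Ge^{-(\chi(g)-\log T)^2}d\beta_T(g)=\int_\R\phi(\theta)\,T^{-i\theta}\Big(\int_Ge^{i\theta\chi}\,d\beta_T\Big)d\theta .$$
The inner integral on the right is bounded by $1$ and converges for each $\theta$. By dominated convergence and the Riemann--Lebesgue lemma, the right side tends to $0$. So the balls do not drift.
\end{proof}

\section{Ergodic theorems for lattices}

We pass to lattices by the induction and duality argument of \cite{GN10,GW07,GN14}. Since Theorem \ref{thm:main} holds for all actions and all norms, no information about the induced action is needed.

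\begin{proof}[Proof of Theorem \ref{thm:lattice}]
We begin with (2), and may assume that $\varphi\ge0$. Let $Z$ be the quotient of $\tilde G\times X$ by the action $(g,x)\gamma=(g\gamma,\gamma^{-1}x)$. It carries a probability measure invariant under left multiplication by $\tilde G$. Put
$$S_T\varphi(g,x)=\sum_{\gamma\in\Gamma_T}\varphi(Gg\gamma,\gamma^{-1}x).$$

Given $\epsilon>0$, choose a relatively compact neighborhood $O$ of $e$ in $\tilde G$ such that multiplying a matrix on both sides by elements of $O$ changes its norm by a factor between $e^{-\epsilon}$ and $e^\epsilon$. Suppose first that the support of $\varphi$ in $Y$ lies in a small open set carrying a smooth section $\mathsf s$ of $\tilde G\to Y$. If this set is small enough, we can choose $g_2\in\tilde G$ and a non-negative $\eta\in C_c(G)$, with $\int\eta(h^{-1})\,dm_G(h)=1$, such that $h\,\mathsf s(y)\in g_2O$ whenever $\eta(h)\ne0$. Define
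$$\Phi(h\,\mathsf s(y),x)=\eta(h)\varphi(y,x),\qquad\tilde\varphi(g,x)=\sum_{\gamma\in\Gamma}\Phi(g\gamma,\gamma^{-1}x),$$
where $\Phi$ is extended by zero. The sum has a bounded number of non-zero terms, so $\tilde\varphi\in L^p(Z)$.

For the $\gamma$ which contribute to $S_T\varphi$, write $g\gamma=h_\gamma\mathsf s(Gg\gamma)$ with $h_\gamma\in G$. For a Borel set $E\subset G$,
$$\int_E\tilde\varphi(h^{-1}g,x)\,dm_G(h)=\sum_{\gamma\in\Gamma}\varphi(Gg\gamma,\gamma^{-1}x)\int_E\eta(h^{-1}h_\gamma)\,dm_G(h).$$
The last integral equals $1$ when $E=G$, and its integrand vanishes unless $\gamma\in g^{-1}hg_2O$. Fix $g_1\in\tilde G$, and let $B_T'$ be the balls in $G$ for the norm $h\mapsto\|g_1hg_2\|$. For all $g$ with $g^{-1}\in Og_1$ we obtain
\begin{equation}\label{eq:sandwich}
\int_{B'_{e^{-\epsilon}T}}\tilde\varphi(h^{-1}g,x)\,dm_G(h)\le S_T\varphi(g,x)\le\int_{B'_{e^{\epsilon}T}}\tilde\varphi(h^{-1}g,x)\,dm_G(h).
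\end{equation}
Apply Theorem \ref{thm:main} and Lemma \ref{lem:volume}(1) to the balls $B'_T$ and the action of $G$ on $Z$. Countably many choices of $g_1$ account for all $g$, so almost everywhere on $\tilde G\times X$,
$$\limsup_{T\to\infty}\frac{S_T\varphi}{V(T)}\le e^{2\sigma\epsilon}\liminf_{T\to\infty}\frac{S_T\varphi}{V(T)}<\infty .$$
This inequality is preserved under finite sums. It therefore holds for every $\varphi\ge0$ as in the theorem and for every $\epsilon$, which proves convergence.

If $\varphi\ne0$, then the limit of $\pi(\beta_T)\tilde\varphi$ has integral $\int_Z\tilde\varphi>0$. By the equivalence of norms and the lower bound in \eqref{eq:sandwich}, the limit of $S_T\varphi/V(T)$ is positive wherever that limit is. This completes the proof of (2).

In (1) the space $Y$ is finite, and we take $\varphi(y,x)=f(x)$. Then $S_T\varphi=\sum_{\gamma\in\Gamma_T}f(\gamma^{-1}x)$ does not depend on $g$. The case $f=1$ shows that $|\Gamma_T|/V(T)$ has a finite positive limit, so (2) gives pointwise convergence. For the maximal inequality, apply the upper bound in \eqref{eq:sandwich} to each of the finitely many pieces of $\varphi$, integrate over $g$ in a small open set, and use the maximal inequality on $Z$. Mean convergence follows.

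Suppose finally that $\tilde G=G$, the balls are balanced, and $\Gamma$ is ergodic on $X$. Then $G$ is ergodic on $Z$, and $\int_Z\tilde\varphi=C_\Gamma\int f\,d\mu$ with $C_\Gamma$ independent of $f$ and $\eta$. Take $g_1=g_2=e$ in \eqref{eq:sandwich} and let $\epsilon\to0$. This gives $S_T\varphi/m_G(B_T)\to C_\Gamma\int f\,d\mu$. Dividing by the same relation for $f=1$ identifies the limit as $\int f\,d\mu$.
\end{proof}

\begin{thebibliography}{CNSW99}

\bibitem[BO12]{BO12} Benoist, Y. and Oh, H., \textit{Effective equidistribution of $S$-integral points on symmetric varieties}. Ann. Inst. Fourier \textbf{62} (2012), 1889--1942.

\bibitem[BM88]{BM88} Bierstone, E. and Milman, P. D., \textit{Semianalytic and subanalytic sets}. Publ. Math. IH\'ES \textbf{67} (1988), 5--42.

\bibitem[BHC62]{BHC62} Borel, A. and Harish-Chandra, \textit{Arithmetic subgroups of algebraic groups}. Ann. of Math. \textbf{75} (1962), 485--535.

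\bibitem[BB20]{BB20} Bowen, L. and Burton, P., \textit{Failure of the $L^1$ pointwise ergodic theorem for $\mathrm{PSL}_2(\R)$}. Geom. Dedicata \textbf{207} (2020), 61--80.

\bibitem[BN15]{BN15} Bowen, L. and Nevo, A., \textit{Hyperbolic geometry and pointwise ergodic theorems}. arXiv:1509.09218.

\bibitem[Br14]{Br14} Breuillard, E., \textit{Geometry of locally compact groups of polynomial growth and shape of large balls}. Groups Geom. Dyn. \textbf{8} (2014), 669--732.

\bibitem[Ca53]{Ca53} Calder\'on, A. P., \textit{A general ergodic theorem}. Ann. of Math. \textbf{58} (1953), 182--191.

\bibitem[Ca68]{Ca68} Calder\'on, A. P., \textit{Ergodic theory and translation-invariant operators}. Proc. Nat. Acad. Sci. USA \textbf{59} (1968), 349--353.

\bibitem[Ch85]{Ch85} Christ, M., \textit{Hilbert transforms along curves. I. Nilpotent groups}. Ann. of Math. \textbf{122} (1985), 575--596.

\bibitem[Ch92]{Ch92} Christ, M., \textit{The strong maximal function on a nilpotent group}. Trans. Amer. Math. Soc. \textbf{331} (1992), 1--13.

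\bibitem[CNSW99]{CNSW99} Christ, M., Nagel, A., Stein, E. M. and Wainger, S., \textit{Singular and maximal Radon transforms: analysis and geometry}. Ann. of Math. \textbf{150} (1999), 489--577.

\bibitem[vdD98]{vdD98} van den Dries, L., \textit{Tame topology and o-minimal structures}. London Math. Soc. Lecture Note Series \textbf{248}, Cambridge University Press, 1998.

\bibitem[GN10]{GN10} Gorodnik, A. and Nevo, A., \textit{The ergodic theory of lattice subgroups}. Annals of Mathematics Studies \textbf{172}, Princeton University Press, 2010.

\bibitem[GN14]{GN14} Gorodnik, A. and Nevo, A., \textit{Ergodic theory and the duality principle on homogeneous spaces}. Geom. Funct. Anal. \textbf{24} (2014), 159--244.

\bibitem[GW07]{GW07} Gorodnik, A. and Weiss, B., \textit{Distribution of lattice orbits on homogeneous varieties}. Geom. Funct. Anal. \textbf{17} (2007), 58--115.

\bibitem[GHW23]{GHW23} Govindan Sheri, A., Hickman, J. and Wright, J., \textit{Lacunary maximal functions on homogeneous groups}. arXiv:2305.04700.

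\bibitem[Hi64]{Hi64} Hironaka, H., \textit{Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II}. Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem[Ko73]{Ko73} Kostant, B., \textit{On convexity, the Weyl group and the Iwasawa decomposition}. Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 413--455.

\bibitem[MNS00]{MNS00} Margulis, G. A., Nevo, A. and Stein, E. M., \textit{Analogs of Wiener's ergodic theorems for semisimple Lie groups. II}. Duke Math. J. \textbf{103} (2000), 233--259.

\bibitem[Ma07]{Ma07} Maucourant, F., \textit{Homogeneous asymptotic limits of Haar measures of semisimple linear groups and their lattices}. Duke Math. J. \textbf{136} (2007), 357--399.

\bibitem[Mo80]{Mo80} Moore, C. C., \textit{The Mautner phenomenon for general unitary representations}. Pacific J. Math. \textbf{86} (1980), 155--169.

\bibitem[NaS84]{NaS84} Nagel, A. and Stein, E. M., \textit{On certain maximal functions and approach regions}. Adv. Math. \textbf{54} (1984), 83--106.

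\bibitem[Ne94]{Ne94} Nevo, A., \textit{Pointwise ergodic theorems for radial averages on simple Lie groups I}. Duke Math. J. \textbf{76} (1994), 113--140.

\bibitem[Ne97]{Ne97} Nevo, A., \textit{Pointwise ergodic theorems for radial averages on simple Lie groups II}. Duke Math. J. \textbf{86} (1997), 239--259.

\bibitem[Ne06]{Ne06} Nevo, A., \textit{Pointwise ergodic theorems for actions of groups}. Handbook of Dynamical Systems, vol. 1B, Elsevier, 2006, 871--982.

\bibitem[NS97]{NS97} Nevo, A. and Stein, E. M., \textit{Analogs of Wiener's ergodic theorems for semisimple groups I}. Ann. of Math. \textbf{145} (1997), 565--595.

\bibitem[RS88]{RS88} Ricci, F. and Stein, E. M., \textit{Harmonic analysis on nilpotent groups and singular integrals. II}. J. Funct. Anal. \textbf{78} (1988), 56--84.

\bibitem[RS92]{RS92} Ricci, F. and Stein, E. M., \textit{Multiparameter singular integrals and maximal functions}. Ann. Inst. Fourier \textbf{42} (1992), 637--670.

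\bibitem[SS12]{SS12} Stein, E. M. and Street, B., \textit{Multi-parameter singular Radon transforms III: real analytic surfaces}. Adv. Math. \textbf{229} (2012), 2210--2238.

\bibitem[Te07]{Te07} Tessera, R., \textit{Volume of spheres in doubling metric measured spaces and in groups of polynomial growth}. Bull. Soc. Math. France \textbf{135} (2007), 47--64.

\bibitem[Wi39]{Wi39} Wiener, N., \textit{The ergodic theorem}. Duke Math. J. \textbf{5} (1939), 1--18.

\bibitem[YC04]{YC04} Yomdin, Y. and Comte, G., \textit{Tame geometry with application in smooth analysis}. Lecture Notes in Mathematics \textbf{1834}, Springer, 2004.

\end{thebibliography}
\end{document}
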